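\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, amscd, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator*{\hocolim}{hocolim}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Genus and coincidences for arbitrary finite groups]{Asymptotics of the genus and coincidences on orbits for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

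\begin{abstract}
For every finite group $G$ we find the asymptotic slope of the fixed point free genus of the joins $G*\dots*G$ and of representation spheres. We also find the sharp constant in the connectivity condition that forces a map from a $G$-space to $\R^m$ to be constant on an orbit. In particular, a Borsuk--Ulam theorem with a linear bound holds if and only if $G$ is an abelian $p$-group; it fails already for the quaternion group. The equivariant maps come from the nilpotence theorem of stable homotopy theory, and the matching obstructions come from torsion points of formal groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group of order $q>1$. How highly connected must a $G$-space be for every continuous map from it to $\R^m$ to be constant on some orbit? For $G=\Z/2$ the answer is the Borsuk--Ulam theorem. Here we answer the question to first order in $m$ for all finite groups, together with the corresponding questions about the genus.

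We begin with the definitions, using the notation of Karasev and Volovikov~\cite{kv}. The letter $p$ always denotes a prime, and $X^{*n}$ is the $n$-fold join of $X$.

\begin{defn}
For a $G$-space $X$, a continuous map $f:X\to\R^m$, and $2\le k\le q$, let $A(f,k)$ be the set of $x\in X$ for which $g\mapsto f(gx)$ takes some value at least $k$ times. Let $N_G(m,k)\le\infty$ be the least $n$ such that $A(f,k)\ne\emptyset$ for every continuous $f:G^{*n}\to\R^m$.
\end{defn}

The same conclusion then holds on every $(n-2)$-connected $G$-space, because such a space receives a $G$-map from $G^{*n}$.

\begin{defn}
Let $D_G$ be the disjoint union of the orbits $G/H$ with $H\ne G$. For a $G$-space $X$ without fixed points, the \emph{fixed point free genus} $g_G(X)$ is the least $n$ for which there is a $G$-map $X\to D_G^{*n}$.
\end{defn}

We write $S(V)$ for the unit sphere of a representation $V$, and $mV$ for the sum of $m$ copies of $V$. For $p$-tori the following is classical, see~\cite{bart1993,vol1992}.

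\begin{thm}
Let $G=(\Z/p)^r$, and let $V$ be a real representation with $V^G=0$. Then
$$
g_G(G^{*n})=n,\quad g_G(S(V))=\dim V,\quad N_G(m,q)=m(q-1)+1.
$$
\end{thm}

For $G=\Z/p$ the bound $N_G(m,k)\le (m-1)(p-1)+k$, conjectured by Cohen and Lusk~\cite{colu}, was established for all $k$ in~\cite{kv}. For cyclic $p$-groups, $K$-theory gives linear estimates, due to Munkholm~\cite{munk} for coincidences and to Bartsch~\cite{bart1990} for the genus. Equivariant maps showing that the estimates for the genus are nearly sharp were constructed by Stolz~\cite{stolz} and Meyer~\cite{meyer}, see also~\cite{crabb}.

For a general $p$-group it is known that $g_G(G^{*n})\to\infty$ and $N_G(m,q)<\infty$, see~\cite{bart1992,bart1993} and~\cite[Lemma~1]{dk}. The proof rests on Carlsson's solution of the Segal conjecture and gives no rate. This is the reason why the proof of the Gromov--Milman conjecture in~\cite{dk} gives no explicit bound. If $G$ is not a $p$-group, even the qualitative Borsuk--Ulam theorem fails~\cite{bart1992}.

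We show that the dividing line for linear estimates is commutativity, and we find the constants.

\begin{defn}
Let $G$ be an abelian $p$-group of exponent $p^\ell$, and let $q_j$ be the number of its elements of order dividing $p^j$. Put
$$
w(G)=1+\Bigl(1-\frac1{q_1}\Bigr)\sum_{j=1}^{\ell-1}q_j,\qquad
\kappa(G)=q-1+\Bigl(1-\frac1{q_1}\Bigr)\sum_{j=1}^{\ell-1}(q-q_j).
$$
If $G$ is not an abelian group of prime power order, put $w(G)=\kappa(G)=\infty$.
\end{defn}

\begin{thm}
\label{join-genus}
For every finite group $G$,
$$
\lim_{n\to\infty}\frac{g_G(G^{*n})}{n}=\frac1{w(G)}.
$$
Moreover, $g_G(G^{*n})\ge n/w(G)-C$, where $C$ depends only on $G$.
\end{thm}

\begin{thm}
\label{coinc}
For every finite group $G$,
$$
\lim_{m\to\infty}\frac{N_G(m,q)}{m}=\kappa(G).
$$
Moreover, $N_G(m,q)\le\kappa(G)m+C$, where $C$ depends only on $G$.
\end{thm}

Thus for a nonabelian $p$-group the genus $g_G(G^{*n})$ is unbounded but sublinear. For $G=\Z/p^\ell$ we get $w=p^{\ell-1}$ and $\kappa=\ell p^{\ell-1}(p-1)$, the constants supplied by $K$-theory. The five groups of order $8$ give the following values.
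$$
\begin{array}{c|ccccc}
G&(\Z/2)^3&\Z/4\times\Z/2&\Z/8&\text{dihedral}&\text{quaternion}\\ \hline
w(G)&1&4&4&\infty&\infty\\
\kappa(G)&7&10&12&\infty&\infty
\end{array}
$$

We also find out when a linear bound of Cohen--Lusk type exists.

\begin{cor}
\label{partial}
If $G$ has an abelian subgroup whose order is a prime power and is at least $k$, then $N_G(m,k)=O(m)$. Otherwise $N_G(m,k)/m\to\infty$.
\end{cor}

The result for representation spheres requires one more notion.

\begin{defn}
A \emph{weight} on a finite abelian $p$-group $B$, written additively, is a function $v:B\setminus\{0\}\to[0,\infty)$ which, with the convention $v(0)=\infty$, satisfies
\begin{align}
v(\chi-\psi)&\ge\min\{v(\chi),v(\psi)\}&&\text{for all }\chi,\psi,\tag{W1}\\
v(\psi)&\ge\sum_{p\chi=\psi}v(\chi)&&\text{for all }\psi\ne0.\tag{W2}
\end{align}
The numbers $\min v$ and $\max v$ are taken over $B\setminus\{0\}$.
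\end{defn}

Let $\widehat G$ be the group of homomorphisms $G\to S^1$, and let $\widehat G_p$ be its $p$-primary part. For a real representation $V$ let $m_\chi$ be the multiplicity of $\chi\in\widehat G$ in $V\otimes\C$, and put
$$
\gamma(V)=\max_p\ \max_v\sum_{\chi\in\widehat G_p\setminus\{0\}}m_\chi v(\chi),
$$
where $v$ runs over the weights on $\widehat G_p$ with values in $[0,1]$. These weights form a finite union of rational polytopes, so $\gamma(V)$ is a computable rational number.

\begin{thm}
\label{sphere-genus}
For every finite group $G$ and every real representation $V$ with $V^G=0$,
$$
g_G(S(mV))=\gamma(V)m+o(m).
$$
\end{thm}

\begin{cor}
\label{bu}
The following conditions on $G$ are equivalent.
\begin{enumerate}
\item There is $c>0$ such that $\dim W\ge c\dim V$ whenever $W^G=0$ and a $G$-map $S(V)\to S(W)$ exists.
\item $G$ is an abelian group of prime power order.
\end{enumerate}
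\end{cor}

\begin{exa}
Let the quaternion group of order $8$ act on $\mathbb H$ by left multiplication and on $\mathop{\rm Im}\mathbb H$ by conjugation. Then $\gamma(\mathbb H)=0$, and $D_G$ maps to $S(\mathop{\rm Im}\mathbb H)$. Hence there are equivariant maps
$$
S^{4n-1}=S(\mathbb H^n)\to S((\mathop{\rm Im}\mathbb H)^m)=S^{3m-1}\quad\text{with}\quad m/n\to0,
$$
although the target has no fixed points.
\end{exa}

The configuration-like space $V(m,q,k)$ consists of the maps $G\to\R^m$ that take no value $k$ times. It is pointed out in~\cite[Section~5]{kv} that its genus is unknown for a general group, even for $k=q$. Let $I[G]\subset\R[G]$ be the augmentation ideal.

\begin{cor}
\label{conf}
For every finite group $G$ and $q/2<k\le q$,
$$
g_G(V(m,q,k))=\gamma(I[G])m+o(m).
$$
If $\widehat G_p\cong(\Z/p^{\ell_p})^{r_p}$ for all $p$, then $\gamma(I[G])=\max_p\ell_p(p^{r_p}-1)$.
\end{cor}

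The appearance of $\widehat G_p$ is not special to spheres.

\begin{thm}
\label{reduction}
Let $G/H_p$ be the largest abelian $p$-group quotient of $G$. Then, uniformly over finite simplicial $G$-complexes $X$ without fixed points,
$$
g_G(X)=\max_p g_{G/H_p}(X^{H_p})+o(\dim X).
$$
\end{thm}

The upper bounds for the genus all come from Theorem~\ref{lifting}, which says that complex cobordism is asymptotically the only obstruction to equivariant maps between high join powers. Its proof uses the nilpotence theorem~\cite{dhs,hs}. For this reason our error terms are not effective. In particular, we do not determine the actual order of growth of $g_G(G^{*n})$ for a nonabelian $p$-group.

Section~\ref{joins} collects elementary facts about the genus. Section~\ref{weights} relates weights to Euler classes. In Section~\ref{nilp} we extract what we need from the nilpotence theorem, and in Section~\ref{maps} we construct the equivariant maps. Section~\ref{lower} contains the lower bounds. The results stated above are deduced in Sections~\ref{genus-proofs} and~\ref{coinc-proofs}.

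\section{Genus and joins}
\label{joins}

From now on a \emph{complex} is a finite simplicial $G$-complex without fixed points. It may be empty, and then its genus is $0$. All representations satisfy $V^G=0$. We put $L=I[G]\otimes\C$. The following facts are standard, see~\cite{bart1993,kv}.

\begin{enumerate}
\item The genus is monotone under $G$-maps, and
$$
g_G(X*Y)\le g_G(X)+g_G(Y),\qquad g_G(X)\le\dim X+1.
$$
\item Every proper subgroup fixes a nonzero vector of $I[G]$. Hence a space of genus at most $n$ maps to $S(nI[G])\subset S(nL)$.
\item If $H$ is normal, then $g_G(X)\ge g_G(X^H)=g_{G/H}(X^H)$.
\item A free complex of dimension at most $n-1$ maps to every $(n-2)$-connected $G$-space, in particular to $G^{*n}$.
\end{enumerate}

Let $\wt X$ be the unreduced suspension of $X$, so that there is a cofibre sequence
$$
X_+\to S^0\xrightarrow{a_X}\wt X.
$$
Then $\wt{X*Y}\simeq\wt X\wedge\wt Y$ and $a_{X*Y}=a_X\wedge a_Y$. The space $\wt{S(V)}$ is the one-point compactification $S^V$. The map $S^0\to S^L$ is denoted simply by $a$. If $X$ maps to $S(cL)$, then $a^c\wedge X_+$ is null.

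We use genuine $G$-spectra and their geometric fixed points $\Phi^H$, see~\cite{may}. The sphere spectrum is $\Sph$, function spectra are denoted by $F(\cdot,\cdot)$, and $D=F(\cdot,\Sph)$. An ordinary spectrum $Z$, such as the complex cobordism spectrum $MU$, is regarded as a $G$-spectrum by inflation, so $\Phi^HZ=Z$. Recall that $\Phi^GZ=(S^{\infty L}\wedge Z)^G$ for every $G$-spectrum $Z$.

\section{Weights and Euler classes}
\label{weights}

In this section $A$ is a nontrivial abelian $p$-group of exponent $p^\ell$, and $B=\widehat A$. We write $B[p^j]$ for the kernel of $p^j$; its order is $q_j$. By (W1) the sets $\{v\ge s\}$ are subgroups. In particular $v(p\chi)\ge v(\chi)$, so $\max v$ is attained on $B[p]$. For a complex representation $W=\chi_1\oplus\dots\oplus\chi_s$ put $v(W)=\sum v(\chi_i)$.

Define integers $w_j$ and a function $v_0$ by
$$
w_j=1+\Bigl(1-\frac1{q_1}\Bigr)\sum_{i=1}^jq_i,\qquad v_0(\chi)=w_j\quad\text{for }\chi\in p^jB\setminus p^{j+1}B.
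$$

\begin{lem}
\label{min-weight}
The function $v_0$ is a weight, with equality in {\rm(W2)} for all nonzero $\psi\in pB$. Every weight $v$ satisfies $v\ge(\min v)v_0$. Finally,
$$
\min v_0=1,\qquad\max v_0=w(A),\qquad v_0(L)=\kappa(A).
$$
\end{lem}

\begin{proof}
Let $0\ne\psi\in p^{j+1}B$. For $i\le j$ the equation $p\chi=\psi$ has exactly $|p^iB\cap B[p]|=q_{i+1}/q_i$ solutions in $p^iB$. With $w_{-1}=0$ we have
$$
\sum_{i=0}^j\frac{q_{i+1}}{q_i}(w_i-w_{i-1})=q_1+\Bigl(1-\frac1{q_1}\Bigr)\sum_{i=2}^{j+1}q_i=w_{j+1}.
$$
If $\psi\notin p^{j+2}B$, no solution lies in $p^{j+1}B$, and this identity is (W2) for $v_0$ with equality. Condition (W1) is clear. The same identity shows, by induction on $j$, that a weight with $\min v\ge1$ is at least $w_j$ on $p^jB$. Lastly, $\max v_0=w_{\ell-1}$ and
$$
v_0(L)=\sum_{j=0}^{\ell-1}(w_j-w_{j-1})\Bigl(\frac{|A|}{q_j}-1\Bigr)=\kappa(A).\qedhere
$$
\end{proof}

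Let $R=\bigoplus_iMU^{2i}(BA)$. Write $e(W)\in R$ for the Euler class of $W$, and put $x_\chi=e(\chi)$ and $e=e(L)=\prod_{\chi\ne0}x_\chi$. A \emph{monomial} is an expression $z=\prod_{\chi\ne0}x_\chi^{n_\chi}$ with $n_\chi\in\Z$. It defines an element of $R[e^{-1}]$, and we put $v(z)=\sum n_\chi v(\chi)$.

The next lemma explains the definition of a weight. The divisibility used in its proof is the one that defines Drinfeld level structures, see~\cite{strick}.

\begin{lem}
\label{monomials}
Let $z,z_1,\ldots,z_s$ be monomials such that $v(z)\ge\min_iv(z_i)$ for every weight $v$. Let $J\subset R[e^{-1}]$ be the $R$-submodule generated by the $z_i$. Then there is $c$ such that $e^cz^N\in J^N$ for all $N\ge1$.
\end{lem}

\begin{proof}
Let $R'$ be the image of $R$ in $R[e^{-1}]$. Multiplying all the monomials by the same power of $e$, we may assume that their exponents are nonnegative. Then $J$ is an ideal of $R'$.

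For any formal group law the formal difference of two variables is their ordinary difference times a unit. Hence
\begin{equation}
\label{difference}
x_{\chi-\psi}=(x_\chi-x_\psi)\cdot(\text{a unit of }R).
\end{equation}
Enumerate $B[p]=\{t_1,\ldots,t_n\}$. Newton's interpolation formula for the $p$-series reads
$$
[p](y)=\sum_{i=0}^{n}c_i\prod_{j=1}^i(y-y_j),
$$
where the $c_i$ are power series over $MU^*$ in $y,y_1,\ldots,y_n$, and only $c_n$ involves $y$. Substitute $y_j=x_{t_j}$. By~\eqref{difference} the differences of these classes are invertible in $R[e^{-1}]$. So the substitutions $y=x_{t_1},\ldots,x_{t_n}$ show in turn that $c_0,\ldots,c_{n-1}$ vanish in $R'$. The substitution $y=x_\chi$ then gives
\begin{equation}
\label{divides}
x_{p\chi}\in R'\prod_{t\in B[p]}x_{\chi+t}.
\end{equation}

We claim that $z$ is integral over $J$. By the valuative criterion~\cite[Propositions~1.1.5 and~6.8.2]{hsw} it is enough to check that $\nu(z)\ge\min_i\nu(z_i)$ for every minimal prime $\mathfrak p$ of $R'$ and every valuation $\nu$ of the fraction field of $R'/\mathfrak p$ that is nonnegative on $R'/\mathfrak p$. Since $e$ is not a zero divisor in $R'$, it does not lie in $\mathfrak p$, and the values $\nu(x_\chi)$, $\chi\ne0$, are finite. They satisfy (W1) by~\eqref{difference} and (W2) by~\eqref{divides}. A failure of our inequality would therefore solve, in an ordered abelian group, a finite system of strict and non-strict homogeneous linear inequalities with integer coefficients. By Farkas' lemma the system would also have a real solution, that is, a weight violating the hypothesis. This proves the claim.

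An equation of integral dependence of degree $d$ gives $z^N\in J^{N-d}$ for $N\ge d$. Since $z_1$ divides a power of $e$, we can choose $c$ with $e^c\in J^d$.
\end{proof}

For the other groups the Euler class carries no information. This is well known, see~\cite{hkr,mnn}; we recall the argument.

\begin{lem}
\label{euler-nilp}
If $G$ is not an abelian group of prime power order, then $e(L)$ is nilpotent in $MU^*(BG)$.
\end{lem}

\begin{proof}
A nonabelian $G$ has an irreducible complex representation $U$ with $\dim U>1$. The projective space $P(U)$ has no fixed points, so it maps to some $S(cL)$, and $e(L)^c$ vanishes in $MU^*(EG\times_GP(U))$. By the projective bundle theorem $MU^*(BG)$ injects into this ring.

If $G$ is abelian, then $L$ contains characters $\chi,\psi$ of distinct prime orders $p,p'$. The class $e(\chi)e(\psi)$ comes from the acyclic space $B\Z/p\wedge B\Z/p'$, so it is zero.
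\end{proof}

\section{A consequence of the nilpotence theorem}
\label{nilp}

There is no group action in this section. We use the nilpotence theorem of Devinatz, Hopkins, and Smith in the form of a sublinear vanishing curve for the Adams--Novikov spectral sequence. Burklund~\cite{burk} used this curve in a similar spirit to bound torsion exponents of the stable stems.

\begin{thm}[Hopkins--Smith]
\label{curve}
Let $\epsilon>0$, and let $n$ be sufficiently large. Let $K$ be a finite spectrum with cells of dimension at most $n$. Suppose that $K\to\Sph$ is a composition of at least $\epsilon n$ maps, each of which becomes null after smashing with $MU$. Then $K\to\Sph$ is null.
\end{thm}

The usual statement is $p$-local: for $n\ge n_0(p,\epsilon)$ and every connective $p$-local spectrum $Z$, the elements of $\pi_n(Z)$ of Adams--Novikov filtration at least $\epsilon n$ are zero. See~\cite[Section~3]{mathew}, and~\cite{hps} for the genericity of vanishing lines on which it rests. To get Theorem~\ref{curve}, apply this to the localizations of $\Sigma^nDK$. Only finitely many primes matter. Indeed, the fibre of $\Sph_{(p)}\to BP$ is $(2p-4)$-connected, so an element of filtration $j$ vanishes anyway when $j(2p-3)>n$.

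Let $I\to\Sph$ be a map of spectra. The smash powers $I^{\wedge T}$, $T\subseteq[M]=\{1,\ldots,M\}$, form a cubical diagram, with arrows from larger sets to smaller ones. Put
$$
K_j=\hocolim_{T\subseteq[M],\ |T|\ge j}I^{\wedge T}.
$$
Thus $K_M=I^{\wedge M}$ and $K_0=\Sph$.

\begin{lem}
\label{threshold}
Suppose that $I$ is finite and that the composition $I\to\Sph\to MU$ is null. Let $0<\epsilon<1$. For large $M$ and $j=\lceil\epsilon M\rceil$, the map $K_j\to\Sph$ is null.
\end{lem}

\begin{proof}
The spectrum $K_j$ is finite, with cells of dimension at most $CM$, where $C$ depends only on $I$. By Theorem~\ref{curve} it suffices to show that each map $K_{s+1}\to K_s$ becomes null after smashing with $MU$.

The arrow $MU\wedge I\to MU$ of $MU$-modules is null, so it is the direct sum of the arrows $MU\wedge I\to0$ and $0\to MU$. Take the $M$-fold external smash power over $MU$. We see that the cube $T\mapsto MU\wedge I^{\wedge T}$ is a direct sum of diagrams, each concentrated at one vertex $T$.

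The summand concentrated at $T$ contributes nothing to $MU\wedge K_s$ if $|T|<s$. Otherwise it contributes $MU\wedge I^{\wedge T}\wedge\wt{\Delta_s}$, where $\Delta_s$ is the order complex of $\{T'\subsetneq T:|T'|\ge s\}$. Passing to complements identifies $\Delta_s$ with the $(|T|-s-1)$-skeleton of the simplex on $T$. For $|T|\ge s+1$ the inclusion $\Delta_{s+1}\subset\Delta_s$ of one skeleton into the next extends over the cone, so $\wt{\Delta_{s+1}}\to\wt{\Delta_s}$ is null.
\end{proof}

\section{Construction of equivariant maps}
\label{maps}

Let $A$, $R$, and $e$ be as in Section~\ref{weights}. For $A$-complexes $X,Y$ consider the $R$-module
$$
\mathcal M(X,Y)=\bigoplus_i\pi_{2i}\bigl(F(\wt X,\wt Y\wedge MU)^{hA}\bigr).
$$
The maps $a_X$ and $a_Y$ induce homomorphisms
$$
\mathcal M(X,Y)\to\mathcal M(\emptyset,Y)\leftarrow\mathcal M(\emptyset,\emptyset)=R.
$$
They become isomorphisms after inverting $e$. Indeed, the Thom isomorphism identifies multiplication by $e$ with the map induced by $a$, and a power of $a$ is null on $DX_+$ and on $Y_+$.

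\begin{defn}
Let $J_A(X,Y)$ be the image of the resulting map $\mathcal M(X,Y)\to R[e^{-1}]$.
\end{defn}

These graded $R$-modules have the following properties.
\begin{itemize}
\item[(J1)] An $A$-map $X\to Y$ gives $1\in J_A(X,Y)$, and composition gives $J_A(X,Y)J_A(Y,Z)\subseteq J_A(X,Z)$.
\item[(J2)] For complex representations the Thom isomorphism gives $e(V)/e(W)\in J_A(S(V),S(W))$.
\item[(J3)] If an element of $R$ vanishes in $MU^*(EA\times_AX)$, its image lies in $J_A(X,\emptyset)$.
\end{itemize}

A $G$-map $X\to Y$ restricts to all fixed point sets, so it implies the hypothesis of the next theorem. The theorem is an asymptotic converse.

\begin{thm}
\label{lifting}
Let $G$ be a finite group, and let $X,Y$ be complexes. Suppose that $1\in J_{G/H}(X^H,Y^H)$ for every normal subgroup $H\ne G$ such that $G/H$ is abelian of prime power order. Then there are $G$-maps
$$
X^{*n}\to Y^{*n}*S(j_nL)\quad\text{with}\quad j_n=o(n).
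$$
\end{thm}

For a ring $G$-spectrum $\mathcal E$ put
$$
\Pi_{\mathcal E}(N,j)=[\wt X^{\wedge N},\ \wt Y^{\wedge N}\wedge S^{jL}\wedge\mathcal E]^G.
$$
Smash products make these groups into a bigraded ring. The element $a$ of bidegree $(0,1)$ is central, because any permutation of the copies of the complex representation $L$ is equivariantly homotopic to the identity. Since $X^G=Y^G=\emptyset$, the colimit of $\Pi_{\mathcal E}(N,j)$ under multiplication by $a$ is $\pi_0\Phi^G\mathcal E$. We call the image of an element in this colimit its \emph{degree}. The degree is multiplicative, and two elements of $\Pi_{\mathcal E}(N,j)$ of the same degree become equal after multiplication by a power of $a$.

Call $\mathcal E$ \emph{good} if there are elements of degree $1$ in $\Pi_{\mathcal E}(N,j)$ with $N\ge1$ and $j/N$ arbitrarily small. We shall use the following remark, which holds because $a$ is central:
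\begin{equation}
\label{powers}
a^cf=a^cf'\quad\Longrightarrow\quad a^cf^M=a^c(f')^M\ \text{ for all }M\ge1.
\end{equation}
If $f$ has bidegree $(N,j)$, the ratio for $a^cf^M$ is $(jM+c)/(NM)$, which tends to $j/N$.

Theorem~\ref{lifting} is the combination of the next three lemmas.

\begin{lem}
Under the hypothesis of Theorem~\ref{lifting}, $MU$ is good.
\end{lem}

\begin{proof}
We show that $\wt E\cF\wedge MU$ is good for every family $\cF$ of proper subgroups, by descending induction. The empty family gives the lemma. For the family of all proper subgroups $\wt E\cF=S^{\infty L}$, and there is an element of degree $1$ with $j=0$.

Let $\cF'$ be obtained from $\cF$ by adding the conjugates of $H\ne G$, and put $Q=N_G(H)/H$. For a $G$-spectrum $Z$ there is a standard map of cofibre sequences (see~\cite{gm,may})
$$
\begin{CD}
(\Phi^HZ)_{hQ}@>>>(\wt E\cF\wedge Z)^G@>>>(\wt E\cF'\wedge Z)^G\\
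@| @VVV @VVV\\
(\Phi^HZ)_{hQ}@>>>(\Phi^HZ)^{hQ}@>>>(\Phi^HZ)^{tQ}.
\end{CD}
$$
The two vertical arrows are given by restriction to $N_G(H)$, the functor $\Phi^H$, and Borel completion, so they respect products. Take
$$
Z=F(\wt X^{\wedge N},\wt Y^{\wedge N}\wedge S^{jL}\wedge MU).
$$
Then $\Phi^HZ$ is given by the same formula with $X^H,Y^H,L^H$. Let $f\in\Pi_{\wt E\cF'\wedge MU}(N,j)$ have degree $1$, and let $\hat f$ be its image in $\pi_0(\Phi^HZ)^{tQ}$. By the diagram, $f$ lifts to $\wt E\cF\wedge MU$ as soon as $\hat f$ comes from the homotopy fixed points, and the lift again has degree $1$. So it suffices to find $c$ such that $a^c\hat f^M$ comes from the homotopy fixed points for all $M$. Here $a$ acts, up to the Thom isomorphism, as $e(L^H)\in MU^*(BQ)$.

If $H$ is not normal, then $L^H$ has a nonzero $Q$-fixed vector and $e(L^H)=0$. If $H$ is normal, then $L^H=I[Q]\otimes\C$, and by Lemma~\ref{euler-nilp} its Euler class is nilpotent unless $Q$ is abelian of prime power order. In all these cases $a^c\hat f^M=0$ for a fixed $c$.

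In the remaining case the hypothesis provides a class $y$ in $\pi_0F(\wt{X^H},\wt{Y^H}\wedge MU)^{hQ}$ with image $1$ in $R[e^{-1}]$. Let $\hat y$ be its image in the Tate group. As in the definition of $J_Q$, the maps $a_{X^H}$ and $a_{Y^H}$ identify the colimit of the groups $\pi_0(\Phi^HZ)^{tQ}$ over $j$ with the same colimit for $N=0$. The class $a^j\hat y^N$ maps to $1$ there by the choice of $y$. So does $\hat f$, because $f\circ a_X^N$ and $a^ja_Y^N$ agree after multiplication by a power of $a$. Hence $a^c\hat f=a^{c+j}\hat y^N$ for some $c$. As in~\eqref{powers}, $a^c\hat f^M=a^{c+jM}\hat y^{NM}$, and this class comes from the homotopy fixed points.
\end{proof}

\begin{lem}
If $MU$ is good, then $\Sph$ is good.
\end{lem}

\begin{proof}
Fix $f\in\Pi_{MU}(N,j_0)$ of degree $1$, and put
$$
Z=\wt X^{\wedge N}\wedge D(\wt Y^{\wedge N}\wedge S^{j_0L}).
$$
This is a finite $G$-spectrum with $\Phi^GZ=\Sph$, and $f$ is a map $Z\to MU$. We shall construct maps $Z^{\wedge M}\to S^{j'L}$ of degree $1$ with $j'/M$ arbitrarily small. They are elements of $\Pi_\Sph(NM,j_0M+j')$, so this proves the lemma.

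For some $c\ge1$ there is $g:Z\to S^{cL}$ of degree $1$. After increasing $c$, the maps $f$ and $g$ have the same image in $[Z,S^{cL}\wedge MU]^G$. So $Z$ maps to the homotopy pullback of
$$
MU\to S^{cL}\wedge MU\leftarrow S^{cL}.
$$
This pullback is the cofibre of $I_\infty\wedge S(cL)_+\to\Sph$, where $I_\infty$ is the fibre of $\Sph\to MU$. Since $Z$ is finite, we may replace $I_\infty$ by a finite subspectrum $I$. We obtain a map $Z\to P$, where $P$ is the cofibre of $I\wedge S(cL)_+\to\Sph$. Equivalently,
$$
P=\hocolim\bigl(\Sph\leftarrow I\xrightarrow{a^c}I\wedge S^{cL}\bigr).
$$
The map $\Sph\to P$ is an equivalence on $\Phi^G$, and $Z\to P$ has degree $1$ because $g$ does. It now suffices to extend $a^{j'}:\Sph\to S^{j'L}$ over $P^{\wedge M}$.

For $U\subseteq[M]$ let $L_U\subseteq McL$ be the sum of the copies of $cL$ indexed by $U$. Then
$$
P^{\wedge M}=\hocolim_{U\subseteq T\subseteq[M]}I^{\wedge T}\wedge S^{L_U},
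$$
where the arrows enlarge $U$ and shrink $T$. Fix $0<\epsilon<1$, and let $M$ and $j=\lceil\epsilon M\rceil$ be as in Lemma~\ref{threshold}. Let $\Gamma(T)$ be the cofibre of
$$
\hocolim_{T'\supseteq T,\ |T'|\ge j}I^{\wedge T'}\to I^{\wedge T}.
$$
It is functorial in $T$, it vanishes for $|T|\ge j$, and $\Gamma(\emptyset)$ is the cofibre of $K_j\to\Sph$. Put $\Theta=\bigcup_{|U|<j}S(L_U)$, so that $\wt\Theta=\bigcup_{|U|<j}S^{L_U}$. For $U\subseteq T$ there are natural maps
$$
I^{\wedge T}\wedge S^{L_U}\to\Gamma(T)\wedge S^{L_U}\leftarrow\Gamma(T)\wedge(S^{L_U}\cap\wt\Theta)\to\Gamma(\emptyset)\wedge\wt\Theta.
$$
The middle map is an equivalence: for $|U|<j$ it is the identity, and for $|U|\ge j$ both sides vanish. Passing to homotopy colimits we get a map $P^{\wedge M}\to\Gamma(\emptyset)\wedge\wt\Theta$, which extends the canonical map from $\Sph$, the term $U=T=\emptyset$.

By Lemma~\ref{threshold} the map $\Sph\to\Gamma(\emptyset)$ has a retraction. The complex $\Theta$ has dimension less than $j'=2jc(q-1)$, so it maps to $S(j'L)$. The composition $P^{\wedge M}\to\wt\Theta\to S^{j'L}$ is the required extension. Since $c$ was chosen before $\epsilon$, the ratio $j'/M$ can be made arbitrarily small.
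\end{proof}

The maps we want may lie far outside the stable range. We reach that range by joining both sides with one large sphere, which can then be used again and again.

\begin{lem}
If $\Sph$ is good, then the conclusion of Theorem~\ref{lifting} holds.
\end{lem}

\begin{proof}
Let $\epsilon>0$. If $f\in\Pi_\Sph(N,j)$ has degree $1$, then $f\circ a_X^N$ and $a^ja_Y^N$ agree after multiplication by some $a^c$. Replacing $f$ by $a^cf^M$, as in~\eqref{powers}, we may assume that they are equal and that $j\le\epsilon N$. For an integer $s$ put
$$
X'=X^{*N}*S(sL),\qquad Y'=Y^{*N}*S(jL)*S(sL).
$$
Then $a_{Y'}$ factors stably through $a_{X'}$, so the composition $X'_+\to S^0\to\wt{Y'}$ is stably null.

For a proper subgroup $H$ put $d_H=\dim_\R L^H=2([G:H]-1)$. We have $d_H>0$, and $d_K>d_H$ for $K\subsetneq H$. The set $(X')^H$ has dimension at most $sd_H+C$, with $C$ independent of $s$, and $(Y')^H$ is $(sd_H-2)$-connected. By the equivariant suspension theorem~\cite[Chapter~IX]{may}, the stabilization map of $\wt{Y'}$ has connectivity at least
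$$
\min\bigl\{2sd_H-1,\ \min_{K\subsetneq H}(sd_K-1)\bigr\}
$$
on $H$-fixed points. For large $s$ this exceeds $\dim(X')^H$ for every proper $H$. As $(X')^G=\emptyset$, our composition is null as a map of $G$-spaces.

A null-homotopy is a $G$-map from $X'$ to the space of paths in $\wt{Y'}$ between the two poles. The meridians embed $Y'$ in this space. By the ordinary Freudenthal theorem the embedding is $(2sd_H-3)$-connected on $H$-fixed points. So for large $s$ obstruction theory gives a $G$-map $X'\to Y'$.

Applying this map $i$ times, each time to a new copy of $X^{*N}$ and to the same factor $S(sL)$, we obtain
$$
X^{*iN}*S(sL)\to Y^{*iN}*S(ijL)*S(sL).
$$
Given $n$, take $i=\lceil n/N\rceil$, and map the fewer than $N$ surplus copies of $Y$ to a fixed sphere $S(c'L)$. This gives $j_n\le\epsilon n+O(1)$, and $\epsilon$ was arbitrary.
\end{proof}

\section{Lower bounds for the genus}
\label{lower}

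Let $A$ be an abelian $p$-group of rank $r\ge1$, and let $B=\widehat A$. The following theorem extends the $K$-theoretic method of~\cite{munk,bart1990} to higher rank. Roots of unity are replaced by torsion points of a formal group of height $r$, as in the character theory of Hopkins, Kuhn, and Ravenel~\cite{hkr}.

\begin{thm}
\label{index}
Let $v$ be a weight on $B$ with positive rational values. There are a weight $v'\ge v$, equal to $v$ if $v=v_0$, a constant $C$, and an invariant $\delta(X)\in[0,\infty]$ of $A$-spaces such that:
\begin{enumerate}
\item $\delta(X)\le\delta(Y)$ if there is an $A$-map $X\to Y$;
\item $\delta(S(W))=v'(W)$ for a complex representation $W$;
\item $\delta(A^{*n})\ge\frac n2\min v-C$;
\item $\delta(X)\le\frac12g_A(X)\max v+C$ if $X^A=\emptyset$.
\end{enumerate}
\end{thm}

Let $\mathbb W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, and let $E$ be Morava $E$-theory of height $r$. It is an even periodic $E_\infty$ ring spectrum~\cite{gh} with $\pi_0E=\mathbb W[[u_1,\ldots,u_{r-1}]]$. In a suitable coordinate its formal group law $\mathbb G$ satisfies
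$$
[p](x)=px+_{\mathbb G}u_1x^p+_{\mathbb G}\dots+_{\mathbb G}u_{r-1}x^{p^{r-1}}+_{\mathbb G}x^{p^r}.
$$

\begin{lem}
\label{realize}
There are a finite extension of $\mathbb W[1/p]$ with ring of integers $\cO$, maximal ideal $\mathfrak m$, and suitably scaled valuation $\nu$, a specialization $u_i\mapsto c_i\in\mathfrak m$, and an injective homomorphism $\chi\mapsto\xi_\chi$ from $B$ to $(\mathfrak m,+_{\mathbb G})$ with the following property. The function $v'(\chi)=\nu(\xi_\chi)$ is a weight, $v'\ge v$, and $v'=v$ on $B[p]$. If $v=v_0$, then $v'=v$.
\end{lem}

\begin{proof}
We work in an algebraic closure of $\mathbb W[1/p]$; only finitely many of its elements will be used. By (W1) there are a complete flag $0=F_0\subset\dots\subset F_r=B[p]$ and numbers $s_1\ge\dots\ge s_r>0$ such that $v=s_i$ on $F_i\setminus F_{i-1}$. Put $c_0=p$ and $c_r=1$. Scale $\nu$ and choose the other $c_i$ so that
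$$
\nu(c_i)=\sum_{j>i}(p^j-p^{j-1})s_j,\qquad0\le i\le r.
$$
The Newton polygon of $[p](x)$ is the broken line through the points $(p^i,\nu(c_i))$, because the cross terms of the formal sum lie above it. So the nonzero roots of $[p](x)$, which are simple, have valuations $s_i$, repeated $p^i-p^{i-1}$ times. Hence there is an isomorphism $t\mapsto\xi_t$ of $B[p]$ onto the group of $p$-torsion points with $\nu(\xi_t)=v(t)$.

Consider the strictly increasing function
$$
\lambda(s)=\sum_{t\in B[p]}\min\{s,v(t)\}.
$$
Conditions (W1) and (W2) give $v(p\chi)\ge\lambda(v(\chi))$. On the other hand, let $0<\nu(y)<\infty$. By the Weierstrass preparation theorem the equation $[p](x)=y$ has $p^r$ roots, and their valuations add up to $\nu(y)$. If $x_0$ is a root of largest valuation, then the root $x_0+_{\mathbb G}\xi_t$ has valuation $\min\{\nu(x_0),v(t)\}$. Thus $\nu(y)=\lambda(\nu(x_0))$.

Suppose that $\xi$ has been defined on a proper subgroup $B'\supseteq B[p]$, with $\nu(\xi_\beta)\ge v(\beta)$ for $\beta\in B'$. Take a coset of order $p$ in $B/B'$, and an element $\chi$ of largest weight in it. Since $\nu(\xi_{p\chi})\ge\lambda(v(\chi))$, the equation $[p](x)=\xi_{p\chi}$ has a root $\xi_\chi$ with $\nu(\xi_\chi)\ge v(\chi)$. This extends $\xi$ to $B'+\Z\chi$. For $\beta\in B'$ the choice of $\chi$ and (W1) give
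$$
v(\chi+\beta)=\min\{v(\chi),v(\beta)\}\le\nu(\xi_{\chi+\beta}).
$$
Every new element is a multiple of some $\chi+\beta$ by an integer prime to $p$, and such a multiplication changes neither side. Continuing, we define $\xi$ on all of $B$. It is injective because it is injective on $B[p]$.

The function $v'$ clearly satisfies (W1), and it satisfies (W2) by the statement about the roots of $[p](x)=y$. Now let $v=v_0$, and suppose that $v'(\psi)=v_0(\psi)$ for a nonzero $\psi\in pB$. By Lemma~\ref{min-weight},
$$
\sum_{p\chi=\psi}v'(\chi)\le v'(\psi)=\sum_{p\chi=\psi}v_0(\chi),
$$
so $v'(\chi)=v_0(\chi)$ for all these $\chi$. Induction on the order gives $v'=v_0$.
\end{proof}

The factor $\frac12$ in Theorem~\ref{index}(4) comes from the next lemma. Its proof uses covers in which every point is missed by only a few sets. This device goes back to Kolmogorov and Ostrand, and Dranishnikov~\cite{dran} applied it to the Lusternik--Schnirelmann category.

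\begin{lem}
\label{circles}
The space $D_A^{*n}$ has an invariant open cover $U_1,\ldots,U_m$, with $m\le n/2+C$ and $C$ depending only on $A$, such that each $U_i$ is a disjoint union of invariant open sets $U_{i,t}$, $t\in B[p]\setminus\{0\}$, and $U_{i,t}$ maps equivariantly to the circle $S(t)$.
\end{lem}

\begin{proof}
Let $t_1,\ldots,t_s$ be the nonzero elements of $B[p]$. Every proper subgroup lies in the kernel of one of them, so $D_A$ maps to the disjoint union of the circles $S(t_b)$. Extending linearly over the join, we get an equivariant map
$$
(y_1,\ldots,y_s):D_A^{*n}\to(nt_1\oplus\dots\oplus nt_s)\setminus\{0\}.
$$
Put $m=\lceil n/2\rceil+\binom s2$, and choose generic complex linear forms $l_1,\ldots,l_m$ on $\C^n$. Define $U_{i,t_b}$ by the conditions
$$
2^{ib}|y_b|>2^{ib'}|y_{b'}|\ \text{ for all }b'\ne b,\qquad l_i(y_b)\ne0.
$$
For fixed $i$ these sets are invariant, open, and disjoint, and $l_i(y_b)/|l_i(y_b)|$ is the required map.

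At a given point, each pair $b\ne b'$ can tie for the maximum of $2^{ib}|y_b|$ for at most one $i$. So for at least $\lceil n/2\rceil$ indices $i$ the maximum is attained at a single $b(i)$, and then $y_{b(i)}\ne0$. If the point is not covered, then $l_i(y_{b(i)})=0$ for all these $i$. This imposes at least $n$ independent real conditions on the forms. Since $\dim D_A^{*n}=n-1$, the tuples of forms for which some point is not covered lie in a semialgebraic set of positive codimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
Choose a basis $\chi_1,\ldots,\chi_r$ of $B$, with orders $n_1,\ldots,n_r$. It embeds $A$ in the torus $T=(S^1)^r$, and every character of $A$ extends to $T$. Put
$$
E'=F(\C P^\infty_+,E),\qquad\cR=F(BT_+,E').
$$
These are even periodic $E_\infty$ rings, and
$$
\cR_0=\pi_0\cR=\mathbb W[[u_1,\ldots,u_{r-1},z,x_1,\ldots,x_r]].
$$
Using Lemma~\ref{realize}, define $\phi:\cR_0\to\cO$ by $u_i\mapsto c_i$ and $x_i\mapsto\xi_{\chi_i}$, sending the auxiliary variable $z$ to a uniformizer. Then $\phi$ is a surjection of regular local rings, so its kernel is generated by a regular sequence $\rho_1,\ldots,\rho_{2r}$. It sends the Euler class of any extension of $\chi$ to $\xi_\chi$. Let
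$$
\cK=\cR/\rho_1\wedge_\cR\dots\wedge_\cR\cR/\rho_{2r}.
$$
This module is even, with $\pi_0\cK=\cO$. Since $\pi_1(\cR/\rho_i)=0$, multiplication by $\rho_i$ is null on $\cR/\rho_i$. Hence every element of $\ker\phi$ acts on $\cK$ by a null map of $\cR$-modules. Therefore
$$
h^*(X)=\pi_{-*}\bigl(F((X_{hA})_+,E')\wedge_\cR\cK\bigr)
$$
is a cohomology theory of $A$-spaces with values in $\cO$-modules, and it has a natural element $1\in h^0(X)$. Define $\delta(X)$ as the valuation of a generator of the annihilator of $1$. Property (1) is immediate.

Suppose that the action on $X$ extends to $T$. Then $X_{hA}\to X_{hT}$ is a product of circle bundles with Euler classes $[n_i](x_i)\in\ker\phi$. Their Gysin cofibre sequences split after smashing with $\cK$. So in this case $\delta(X)$ may be computed with $X_{hT}$ in place of $X_{hA}$. For $X=S(W)$ we get the module $\cK/e(W)$, whose $\pi_0$ is $\cO/\phi(e(W))$. This proves (2).

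For (3), let $X_d\subset ET$ be the preimage of the $(2d-2)$-skeleton of $BT=(\C P^\infty)^r$. It is a free $A$-complex of dimension $2d-2+r$, so it maps to $A^{*n}$ when $2d+r\le n+1$. The $E'$-cohomology of the skeleton is $\cR_0/\fa^d$ in even degrees, where $\fa=(x_1,\ldots,x_r)$, and zero in odd degrees. The K\"unneth spectral sequence~\cite[Chapter~IV]{ekmm} for the smash product with $\cK$ starts from
$$
\mathop{\rm Tor}\nolimits_s^{\cR_0}(\cR_0/\fa^d,\cO),\qquad0\le s\le2r.
$$
The term with $s=0$ is $\cO/\phi(\fa)^d$. It is generated by $1$, whose annihilator there has valuation at least $d\min v$. It receives fewer than $2r$ differentials, from subquotients of the groups $\mathop{\rm Tor}\nolimits_{s-1}^{\cR_0}(\fa^d,\cO)$ with $s\ge2$. The direct sum of these groups over all $d$ is a finitely generated module over the Noetherian Rees algebra $\bigoplus_d\fa^d$, and it vanishes after inverting $x_1$. So all of them are annihilated by one power of $\xi_{\chi_1}\ne0$, independent of $d$. Hence $\delta(X_d)\ge d\min v-C$, which gives (3).

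For (4), take the cover of Lemma~\ref{circles} with $n=g_A(X)$. The Euler class of $t$ vanishes on $(U_{i,t})_{hA}$, so $\xi_t$ annihilates $h^*(U_{i,t},U')$ for every invariant open $U'\subseteq U_{i,t}$. Let $\xi\in\cO$ have valuation $\max v$. It is divisible by all the $\xi_t$ with $t\in B[p]\setminus\{0\}$. By excision it therefore annihilates
$$
h^*(U_1\cup\dots\cup U_i,\ U_1\cup\dots\cup U_{i-1})
$$
for each $i$. Thus $\xi^m$ annihilates $h^*(D_A^{*n})$, and $\delta(X)\le m\max v$.
\end{proof}

\section{Proofs of the theorems on the genus}
\label{genus-proofs}

We first settle the case of a free source and an arbitrary target representation. In the formulas below $o(n)L$ stands for $j_nL$ with $j_n=o(n)$.

\begin{thm}
\label{free-source}
If $G$ is not an abelian group of prime power order, there are $G$-maps $G^{*n}\to S(o(n)L)$.

If $G$ is an abelian $p$-group and $W\ne0$ is a complex representation with $v_0(W)=d$, there are $G$-maps
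$$
G^{*2dn}\to S(nW\oplus o(n)L).
$$
Conversely, a $G$-map $G^{*n}\to S(W)$ implies $n\le2v_0(W)+C$, where $C$ depends only on $G$.
\end{thm}

\begin{proof}
If $X$ is free, the hypothesis of Theorem~\ref{lifting} holds for every $H\ne1$ by (J1), since $X^H=\emptyset$. So the first claim is Theorem~\ref{lifting} for $X=G$ and $Y=\emptyset$.

Let $G$ be an abelian $p$-group. By Lemma~\ref{min-weight}, $v(W)\ge d\min v$ for every weight $v$. Apply Lemma~\ref{monomials} to $z=e(W)$ and the monomials $x_\chi^d$. It gives $c$ such that, for every $N$, the element $e^ce(W)^N$ of $R[e^{-1}]$ is an $R$-linear combination of products of $dN$ classes $x_\chi$. Each $x_\chi$ has skeletal filtration at least $2$, so such products vanish on the $(2dN-1)$-dimensional space $G^{*2dN}/G$. By (J1)--(J3),
$$
1\in J_G\bigl(G^{*2dN},S(NW\oplus cL)\bigr).
$$
Theorem~\ref{lifting} now gives maps $G^{*2dNi}\to S(NiW\oplus(ci+o(i))L)$. Since $c$ does not depend on $N$, the second claim follows.

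The last claim follows from Theorem~\ref{index}(1)--(3) with $v=v_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{join-genus}]
If $w(G)=\infty$, use Theorem~\ref{free-source} and the dimension bound for the genus. Let $G$ be an abelian $p$-group. Theorem~\ref{index}(3),(4) with $v=v_0$ gives $g_G(G^{*n})\ge n/w(G)-C$. For the upper bound apply Theorem~\ref{free-source} to a single character $W$ with $v_0(W)=w(G)$. It gives $g_G(G^{*2w(G)n})\le2n+o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere-genus}]
Put $U=V\otimes\C$, so that $S(mU)=S(2mV)$. By monotonicity it is enough to show that $g_G(S(mU))=2\gamma(V)m+o(m)$.

For the lower bound we may assume $\gamma(V)>0$. Choose a prime $p$ and a rational weight $v$ at which the maximum is attained. Then $B=\{v>0\}$ is a subgroup of $\widehat G_p$, and $v$ is a positive weight on it. Let $H$ be the common kernel of the characters in $B$, so that $B=\widehat{G/H}$. By Theorem~\ref{index}(2),(4),
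$$
m\gamma(V)\le\delta(S(mU^H))\le\tfrac12g_{G/H}(S(mU^H))+C\le\tfrac12g_G(S(mU))+C.
$$

For the upper bound take positive integers $b,d$ with $b/d\ge\gamma(V)$. Let $Z$ be the disjoint union of the circles $S(t)$ over all $t\in\widehat G$ of prime order. Then $g_G(Z)\le2$.

Let $A=G/H$ be a nontrivial abelian $p$-group. A weight $v$ on $\widehat A$, extended by zero, is a weight on $\widehat G_p$. Hence $d\,v(U^H)\le b\max v$. So Lemma~\ref{monomials} applies to $z=e(U^H)^{-d}$ and the monomials $x_t^{-b}$, where $t\in\widehat A$ has order $p$. It gives $c$ such that for every $N$
$$
1=\sum_\alpha r_\alpha\frac{e(dNU^H)}{e(W_\alpha)e^c},
$$
where $r_\alpha\in R$ and each $W_\alpha$ is a sum of $bN$ characters of $A$ of order $p$. The sphere $S(W_\alpha)$ is contained in $(Z^H)^{*bN}$. Choose one $c$ that serves all such $H$. By (J1) and (J2), the hypothesis of Theorem~\ref{lifting} holds for
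$$
X=S(dNU),\qquad Y=Z^{*bN}*S(cL).
$$
Therefore
$$
g_G(S(dNiU))\le2bNi+2c(q-1)i+o(i).
$$
Letting first $i$ and then $N$ tend to infinity, we get $\limsup g_G(S(mU))/m\le2b/d$. Finally, let $b/d$ tend to $\gamma(V)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bu}]
Let $G$ be an abelian $p$-group and $n=\dim V\ge1$. Since $G^{*n}$ maps to $S(V)$, we have $\dim W\ge g_G(G^{*n})\ge\max\{1,n/w(G)-C\}$, which implies (1).

Any other group has either an irreducible complex representation of dimension greater than $1$, or a nontrivial character whose order is not a prime power. The underlying real representation $V$ has $\gamma(V)=0$. By Theorem~\ref{sphere-genus}, $S(mV)$ maps to $S(o(m)I[G])$, so (1) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conf}]
The space $V(m,q,q)$ is equivariantly homotopy equivalent to $S(mI[G])$. It contains $V(m,q,k)$, and for $k>q/2$ the two genera differ by at most $q-k$, by~\cite[Lemma~5.4]{kv}. This proves the first claim.

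For $I[G]$ we have $m_\chi=1$ for all $\chi\ne0$. Let $v$ be a weight on $(\Z/p^\ell)^r$ with values in $[0,1]$. The elements of order $p$ have total weight at most $p^r-1$. By (W2), the total weight of the elements of order $p^{j+1}$ is at most that of the elements of order $p^j$. So $\sum_{\chi\ne0}v(\chi)\le\ell(p^r-1)$, with equality for $v=v_0/\max v_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
For $p\ne p'$ we have $H_pH_{p'}=G$, so the sets $X^{H_p}$ are disjoint. Their union $X_0$ therefore has genus $\max_pg_{G/H_p}(X^{H_p})$, and this is a lower bound for $g_G(X)$.

After two barycentric subdivisions, the stabilizer of every simplex fixes it pointwise, and the stabilizers of its vertices form a chain. For each conjugacy class $(H)$ of subgroups containing no $H_p$, let $X_{(H)}$ be the subcomplex spanned by the vertices with stabilizers in $(H)$. On $X_{(H)}$ the stabilizer of a point is locally constant and conjugate to $H$. The complex $X$ embeds in the join of $X_0$ and all the $X_{(H)}$.

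If $H$ is not normal, $X_{(H)}$ maps to $G/N_G(H)$ and has genus at most $1$. If $H$ is normal, $X_{(H)}$ is a free $G/H$-complex and maps to $(G/H)^{*(\dim X+1)}$. As $H$ contains no $H_p$, we have $w(G/H)=\infty$, and the genus of this join is $o(\dim X)$ by Theorem~\ref{join-genus}. Subadditivity completes the proof.
\end{proof}

\section{Proofs of the coincidence theorems}
\label{coinc-proofs}

A continuous map $f:X\to\R^m$ defines the $G$-map
$$
\widehat f:X\to m\R[G],\qquad\widehat f(x)=\sum_{g\in G}f(g^{-1}x)\,g,
$$
and every $G$-map to $m\R[G]$ arises in this way. Hence a map $f$ with $A(f,q)=\emptyset$ exists if and only if there is a $G$-map $X\to S(mI[G])$.

\begin{proof}[Proof of Theorem~\ref{coinc}]
As a real representation, $L=2I[G]$. If $\kappa(G)=\infty$, Theorem~\ref{free-source} gives maps $G^{*n}\to S(o(n)I[G])$, so $N_G(m,q)/m\to\infty$.

Let $G$ be an abelian $p$-group, so that $v_0(L)=\kappa(G)$. A map $G^{*n}\to S(mI[G])\subseteq S(\lceil m/2\rceil L)$ forces $n\le\kappa(G)(m+1)+C$, by the last claim of Theorem~\ref{free-source}. This is the upper bound for $N_G(m,q)$. The same theorem with $W=L$ gives maps
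$$
G^{*2\kappa(G)n}\to S\bigl((2n+o(n))I[G]\bigr),
$$
so $N_G(m,q)\ge\kappa(G)m-o(m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{partial}]
If $H$ is a subgroup with $|H|\ge k$, then $N_G(m,k)\le N_H(m,|H|)$, because $G^{*n}$ is an $(n-2)$-connected $H$-space. Together with Theorem~\ref{coinc} this gives the first claim.

Now suppose that $\kappa(H)=\infty$ for all subgroups with $|H|\ge k$. For each of them $G^{*n}$ maps $H$-equivariantly to $H^{*n}$, so there is a map from $G^{*n}$ to $\R^{o(n)}$ that is not constant on any $H$-orbit. Let $f$ be the direct sum of these maps. Add $q^2$ more coordinates:
$$
f'(x)=\Bigl(f(x),\ \bigl(|f(gx)-f(g'x)|\bigr)_{g,g'\in G}\Bigr).
$$
Fix $x$, and put $d(g,g')=|f(gx)-f(g'x)|$. The equality $f'(hx)=f'(x)$ means that right multiplication by $h$ preserves $d$ and that $d(h,1)=0$. The elements $h$ with these properties form a subgroup, since for two of them
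$$
d(hh',1)\le d(hh',h')+d(h',1)=d(h,1)+d(h',1)=0.
$$
The map $f$ is constant on the orbit of $x$ under this subgroup, so the subgroup has fewer than $k$ elements. As $x$ was arbitrary, $A(f',k)=\emptyset$, and the target of $f'$ has dimension $o(n)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bart1990} T.~Bartsch. On the genus of representation spheres. \emph{Comment. Math. Helv.} 65 (1990), 85--95.

\bibitem{bart1992} T.~Bartsch. On the existence of Borsuk--Ulam theorems. \emph{Topology} 31 (1992), 533--543.

\bibitem{bart1993} T.~Bartsch. \emph{Topological methods for variational problems with symmetries}. Lecture Notes in Math. 1560, Springer, 1993.

\bibitem{burk} R.~Burklund. How big are the stable homotopy groups of spheres? Preprint, 2022.

\bibitem{colu} F.~Cohen, E.L.~Lusk. Configuration-like spaces and the Borsuk--Ulam theorem. \emph{Proc. Amer. Math. Soc.} 56 (1976), 313--317.

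\bibitem{crabb} M.C.~Crabb. The Borsuk--Ulam property for cyclic $p$-groups. Preprint, 2022.

\bibitem{dhs} E.S.~Devinatz, M.J.~Hopkins, J.H.~Smith. Nilpotence and stable homotopy theory I. \emph{Ann. of Math.} 128 (1988), 207--241.

\bibitem{dk} V.L.~Dol'nikov, R.N.~Karasev. Dvoretzky type theorems for multivariate polynomials and sections of convex bodies. \emph{Geom. Funct. Anal.} 21 (2011), 301--318; arXiv:1009.0392.

\bibitem{dran} A.N.~Dranishnikov. The Lusternik--Schnirelmann category and the fundamental group. \emph{Algebr. Geom. Topol.} 10 (2010), 917--924.

\bibitem{ekmm} A.D.~Elmendorf, I.~Kriz, M.A.~Mandell, J.P.~May. \emph{Rings, modules, and algebras in stable homotopy theory}. Amer. Math. Soc., 1997.

\bibitem{gh} P.G.~Goerss, M.J.~Hopkins. Moduli spaces of commutative ring spectra. In \emph{Structured ring spectra}, Cambridge Univ. Press, 2004, 151--200.

\bibitem{gm} J.P.C.~Greenlees, J.P.~May. Generalized Tate cohomology. \emph{Mem. Amer. Math. Soc.} 113 (1995), no.~543.

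\bibitem{hkr} M.J.~Hopkins, N.J.~Kuhn, D.C.~Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.} 13 (2000), 553--594.

\bibitem{hps} M.J.~Hopkins, J.H.~Palmieri, J.H.~Smith. Vanishing lines in generalized Adams spectral sequences are generic. \emph{Geom. Topol.} 3 (1999), 155--165.

\bibitem{hs} M.J.~Hopkins, J.H.~Smith. Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148 (1998), 1--49.

\bibitem{hsw} C.~Huneke, I.~Swanson. \emph{Integral closure of ideals, rings, and modules}. Cambridge Univ. Press, 2006.

\bibitem{kv} R.N.~Karasev, A.Yu.~Volovikov. Configuration-like spaces and coincidences of maps on orbits. \emph{Algebr. Geom. Topol.} 11 (2011), 1033--1052.

\bibitem{mathew} A.~Mathew. Examples of descent up to nilpotence. In \emph{Geometric and topological aspects of the representation theory of finite groups}, Springer, 2018, 269--311.

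\bibitem{mnn} A.~Mathew, N.~Naumann, J.~Noel. Derived induction and restriction theory. \emph{Geom. Topol.} 23 (2019), 541--636.

\bibitem{may} J.P.~May et al. \emph{Equivariant homotopy and cohomology theory}. CBMS Regional Conf. Ser. in Math. 91, Amer. Math. Soc., 1996.

\bibitem{meyer} D.M.~Meyer. $\Z/p$-equivariant maps between lens spaces and spheres. \emph{Math. Ann.} 312 (1998), 197--214.

\bibitem{munk} H.J.~Munkholm. On the Borsuk--Ulam theorem for $\Z_{p^\alpha}$ actions on $S^{2n-1}$ and maps $S^{2n-1}\to\R^m$. \emph{Osaka J. Math.} 7 (1970), 451--456.

\bibitem{stolz} S.~Stolz. The level of real projective spaces. \emph{Comment. Math. Helv.} 64 (1989), 661--674.

\bibitem{strick} N.P.~Strickland. Finite subgroups of formal groups. \emph{J. Pure Appl. Algebra} 121 (1997), 161--208.

\bibitem{vol1992} A.Yu.~Volovikov. A theorem of Bourgin--Yang type for $\Z_p^n$-action. \emph{Mat. Sb.} 183:7 (1992), 115--144.

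\end{thebibliography}

\end{document}
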